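\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\imag}{\mathbf{i}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\ra}{\mathrm{a}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill $\square$\medskip}

\begin{document}
\title{Factorization Formulas for $2D$ Critical Percolation\\ with a Single Boundary Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For critical site percolation on the triangular lattice in the half-plane we study the ratio
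$\prob(u\lra w_1\lra w_2)^2/\,\prob(u\lra w_1)\prob(u\lra w_2)\prob(w_1\lra w_2)$.
Conijn (2015) proved that it converges to the Kleban--Simmons--Ziff constant $K_F$ when two of the three points lie on the boundary.
We show that one boundary point $u$ is enough for a factorization formula: the limit does not depend on $u$, and is an explicit function $K$ of the hyperbolic distance between $w_1$ and $w_2$. The same holds in simply connected domains with arbitrary boundary.
The function $K$ tends to $K_F$ at infinity and to the square of the Delfino--Viti constant at zero, which expresses that constant in Gamma values.
We also prove that there is no factorization into pair functions when all three points are interior.
\end{abstract}

\begin{center}
{\small {\it 2020 Mathematics Subject Classification.} 60K35 (82B43, 60J67).}
\end{center}

\section{Introduction and Main results.}
This paper is about connection probabilities of critical site percolation on the triangular lattice; background can be found in \cite{G99,W09}.
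Smirnov's theorem \cite{S01} describes the scaling limit of this model, but explicit formulas involving several interior points remain rare.
A factorization formula expresses the probability that three points share a cluster through functions of the three pairs.
Such formulas are known in the full plane, where they are forced by M\"obius covariance \cite{Cam24}, and in the half-plane when at most one point is interior. Here we determine how many interior points the half-plane allows.

Let $\prob_\eta$ be critical percolation on the sites of the triangular lattice of mesh $\eta$ that lie in the closure of $\HP=\{\Im z>0\}$. Points are identified with nearest sites, and $\lra$ denotes connection by an open path. Put
\[
 R_\eta(z_1,z_2,z_3):=\frac{\prob_\eta(z_1\lra z_2\lra z_3)^2}{\prob_\eta(z_1\lra z_2)\,\prob_\eta(z_1\lra z_3)\,\prob_\eta(z_2\lra z_3)}.
\]
We view sites as hexagons. A \emph{lattice domain} is a simply connected domain that is the interior of a finite union of hexagons.
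The hyperbolic distance is normalized by $\tanh(d(w_1,w_2)/2)=|w_1-w_2|/|w_1-\bar w_2|$, so it is infinite if one of the points is real.
For $d\in(0,\infty)$ let
\[
 k=e^{-d},\qquad L=\frac{\pi\,\mathbf K(\sqrt{1-k^2})}{2\,\mathbf K(k)},\qquad q=e^{-L},
\]
where $\mathbf K(k)$ is the complete elliptic integral of the first kind with modulus $k$. Then $L$ increases from $0$ to $\infty$ with $d$.
We write $\theta_j(z)=\theta_j(z,q)$ for the Jacobi theta functions of \cite{WW}, so that $\theta_4(z,q)=\sum_{n\in\ZZ}(-1)^nq^{n^2}e^{2\imag nz}$, and $\theta_j=\theta_j(0)$. Define
\begin{align*}
 S&:=\frac1\pi\int_0^\pi\frac{\theta_4(2\sigma,q^{8/3})}{\theta_4(\sigma)^{3/2}}\,d\sigma,\\
 N&:=\frac1\pi\int_\RR\int_0^\pi\frac{\theta_1(z/2)^{4/3}\,\theta_4(\sigma+z)}{\theta_1(z)^2\,\theta_4(\sigma)^{5/2}}\,d\sigma\,dx,\qquad z=\frac\pi2+\imag x,
\end{align*}
with the branch that is positive at $x=0$, and
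\begin{equation}\label{eq:K}
 K(d):=\frac{8\pi\,\Gamma(2/3)^2}{\Gamma(1/6)^2}\cdot\frac{(\theta_3\theta_4)^{1/4}}{\theta_2^{2/3}}\cdot\frac{S^2}{N}.
\end{equation}
The first theorem requires only one of the three points to be on the boundary.

\begin{thm}\label{thm:main}
Let $u\in\RR$ and $w_1,w_2\in\overline\HP$ be distinct. Then
\begin{equation}
 \lim_{\eta\to0}R_\eta(u,w_1,w_2)=K(d(w_1,w_2)),
\end{equation}
where
\[
 K(\infty):=\lim_{d\to\infty}K(d)=K_F=\frac{2^7\pi^5}{3^{3/2}\Gamma(1/3)^9}=1.0607\ldots
\]
The ratio also converges to $K(d)$ for percolation in any sequence of lattice domains $\Omega$, with arbitrary boundary hexagons $u$, provided that $\mathrm{dist}(w_1,\partial\Omega)/\eta\to\infty$ and that the hyperbolic distance in $\Omega$ between $w_1$ and $w_2$ tends to $d\in(0,\infty)$.
\end{thm}

The case of two boundary points and one interior point was predicted in \cite{KSZ06,SKZ07}. It was proved in the continuum by Beliaev and Izyurov \cite{BI12}, and on the lattice by Conijn \cite[Theorem 1]{Con15}. Cai \cite{Cai26} has extended the continuum formula, still with one interior point, to $CLE_\kappa$ for $4<\kappa<8$.

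With two interior points the triple $(u,w_1,w_2)$ has two conformal invariants, so the independence of $u$ is not a consequence of conformal invariance. It says that, as a function of $u$, the three-point probability is asymptotically proportional to the geometric mean of $\prob_\eta(u\lra w_1)$ and $\prob_\eta(u\lra w_2)$.
The remaining factor $\prob_\eta(w_1\lra w_2)$ is evaluated in the course of the proof. Expansions of it in conformal blocks were proposed in \cite{DJNS26,JSW26}; we do not use them.

The second theorem replaces $u$ by an interval. Of the three conformal invariants, only two enter.

\begin{thm}\label{thm:arc}
Let $w_1,w_2\in\HP$ be distinct and let $J=[x_1,x_2]\subset\RR$, $x_1<x_2$. Then
\begin{equation}\label{eq:arc}
 \lim_{\eta\to0}\frac{\prob_\eta(w_1\lra J,\ w_2\lra J)}{\prob_\eta(w_1\lra J)\,\prob_\eta(w_2\lra J)}=\psi(A,L),
 \qquad A:=\frac1{\theta_2^2}\int_J\frac{\sqrt{\Im w_1\,\Im w_2}}{|x-w_1||x-w_2|}\,dx,
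\end{equation}
where $\psi$ is the explicit function \eqref{eq:psi}.
\end{thm}

A similar loss of one variable, for a single interior point, was discovered by Simmons, Ziff and Kleban \cite{SZK09}; see \cite{BI12} and \cite[Theorem 2]{Con15}.

It is natural to ask whether the last boundary point can be dispensed with too. The third theorem shows that it cannot, and identifies the other end of the function $K$.

\begin{thm}\label{thm:bulk}
\textup{(a)} We have
\[
 \lim_{d\to0}K(d)=K_0:=\frac{3^{3/2}}{2^{13/4}\pi^2}\left(\frac{\Gamma(1/8)\Gamma(3/8)\Gamma(2/3)}{\Gamma(1/6)}\right)^2=1.0445\ldots,
\]
and for percolation in the full plane $R_\eta(z_1,z_2,z_3)\to K_0$ for all distinct $z_1,z_2,z_3$.

\noindent\textup{(b)} In the half-plane there is no symmetric positive function $f$ such that
$R_\eta(z_1,z_2,z_3)\to f(z_1,z_2)f(z_1,z_3)f(z_2,z_3)$ for all distinct $z_1,z_2,z_3\in\HP$.
\end{thm}

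The number $\sqrt{K_0}=1.02201\ldots$ was predicted by Delfino and Viti \cite{DV11} as a value of the imaginary DOZZ formula. Camia \cite{Cam24} proved that the full-plane ratio converges to a constant independent of the points, and we use this. Ang, Cai, Sun and Wu \cite{ACSW} identified the constant by means of Liouville quantum gravity. Part (a) identifies it by a different route.

\medskip\noindent\textbf{Remark: }We do not obtain a formula for three interior points of the half-plane.

The proofs follow the $SLE_6$ martingale method of \cite{LSW02,BI12}. Miller and Werner \cite{MW26} recently stressed the reach of this method, and their formula for annulus crossings is an Euler integral of the same type as ours. The main new step is Proposition \ref{prop:red}, which reduces the equation for two interior points to a non-stationary Lam\'e equation in the variable $A$. It was suggested by the conformal field theory correspondences in \cite{RT05,FLNO09}. To solve that equation we combine a screening integral in the spirit of \cite{DF84} with a kernel identity of the kind used in \cite{AL20}. Both are verified below.

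\bigskip
Section \ref{sec:prelim} collects facts on percolation and theta functions. Section \ref{sec:ratio} compares one-arm like events. The martingales are constructed in Sections \ref{sec:red} and \ref{sec:sol}, and the three theorems are proved in Sections \ref{sec:pfarc}--\ref{sec:pfbulk}.

\section{Notation and Preliminaries.}\label{sec:prelim}
Lattice domains are rescaled to have mesh $1$. We write $\prob_\Omega$ for percolation in $\Omega$ and $r(w,\Omega)$ for the conformal radius. For an arc $J$ of $\partial\Omega$, let $\cl(J)$ be the union of the open clusters having an edge in $J$; thus $w\lra J$ means $w\in\cl(J)$. Limit statements for lattice domains apply to the half-plane too: for each $\eta$, truncate it so far away that the probabilities involved change by a factor $1+o(1)$. The RSW estimates and the FKG inequality are used freely, and $c,C$ are positive constants that may change from line to line.

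Consider a marked domain $(\Omega,J,w_1,w_2)$. Map it conformally to the unit disc so that $w_1$ goes to $0$ and $J$ goes to $\{e^{\imag s}:0\le s\le\xi\}$. Then $w_2$ goes to $e^{\imag Z}$ with $Z=X+\imag Y$ and $e^{-Y}=\tanh(d/2)$. We call $(\xi,Z)$ the \emph{shape}, and we measure lengths of boundary arcs in the disc. The arc $J$ may be trivial or all of $\partial\Omega$; it keeps a marked starting point. The harmonic measure of $J$ from $w_j$ is $\omega_j$, and
\[
 s_j:=\sin(\pi\omega_j),\qquad \Pi:=\big(\sin(\pi\omega_1/2)\sin(\pi\omega_2/2)\big)^{1/3}.
\]
A sequence of marked lattice domains \emph{converges} if $r(w_1,\Omega)\to\infty$ and the shapes have a limit with $\xi\in[0,2\pi]$ and $Y\in(0,\infty)$. The same words are used when there is no $w_2$. For a short arc $I$, let $\gamma_\lambda$ be the crosscut whose image in the disc lies on the circle of radius $\lambda$ around the midpoint of $I$.

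We rely on three known results. The first two are due to Smirnov \cite{S01} (see also \cite{CN07,W09}). We need them in their Carath\'eodory form, for which see \cite{KhS21,KS17}.

\medskip\noindent\textbf{(P1)} \emph{Cardy's formula.} If $r(w_1,\Omega)\to\infty$ and the images in the disc of four boundary points have distinct limits, then the crossing probability converges to the value given by Cardy's formula. In particular RSW bounds hold for quadrilaterals of fixed position in the disc. Moreover, an arc of length at most $3\eps$ is joined to $\gamma_\lambda$ by an open path with limiting probability at most $C(\eps/\lambda)^{1/3}$, and likewise by a closed path.

\medskip\noindent\textbf{(P2)} \emph{Convergence to $SLE_6$.} Declare $J$ open and the rest of $\partial\Omega$ closed, and run the exploration path from the starting point of $J$. After each step remove the revealed hexagons and keep the component of $w_1$. The new $J$ is the part of its boundary lying on the old $J$ or on revealed open hexagons. Let $r_j$ be the current conformal radius at $w_j$ divided by the initial one, and parametrize time by $r_1=e^{-t}$. Along a convergent sequence, $(\xi,Z,r_2)$ converges in law to the solution of
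\begin{equation}\label{eq:sde}
 d\xi=\cot\frac\xi2\,dt-\sqrt6\,dB,\qquad dZ=\cot\frac Z2\,dt-\sqrt6\,dB,\qquad d\log r_2=-\frac{\sinh^2Y}{Q^2}\,dt,
\end{equation}
where $Q=\cosh Y-\cos X$ and $B$ is a Brownian motion. The convergence is uniform as long as $t$ and $d$ stay bounded and $\xi\in[\eps,2\pi-\eps]$.

Here we used locality: up to a time change, $SLE_6$ does not depend on its boundary or interior target until the targets are separated \cite{SW05}. Also, by the Beurling estimate, a hexagon touching the boundary has a uniformly small image in the disc. Hence removing the revealed hexagons instead of the path makes no difference in the limit, and a single step changes $(\xi,Z,r_1,r_2)$ by $o(1)$.

\medskip\noindent\textbf{(P3)} \emph{One interior point} (\cite[Lemma 2.2]{BI12}, refining \cite{LSW02}). Let $\rho$ be the conformal radius at $w$ of the component of $w$ in $\Omega\setminus\cl(J)$, with $\rho=0$ if $w\in\cl(J)$. There is $c_0>0$ such that, in the half-plane and for an interval $J$ of harmonic measure $\omega$ from $w$,
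\[
 \lim_{\eta\to0}\prob_\eta\big(\rho<s\,r(w,\HP)\big)\sim c_0\,s^{5/48}\sin(\pi\omega/2)^{1/3}\qquad(s\to0).
\]

The process $(Z,r_1,r_2)$ in \eqref{eq:sde} does not involve $\xi$. Put $W_t:=(r_1r_2)^{-5/48}$ and let $T_n$ be the time at which $d$ reaches $n$. Since $dY/dt=-\sinh Y/Q\le-\tanh(Y/2)$, both $T_n$ and $W_{T_n}$ are bounded random variables. In the \emph{$\eps$-restarted process}, $\xi$ jumps to $2\eps$ whenever it hits $\eps$, and to $2\pi-2\eps$ whenever it hits $2\pi-\eps$.

\begin{lem}\label{lem:diff}
\textup{(a)} The expected number of jumps of the $\eps$-restarted process up to time $t$ is at most $C(1+t)\eps^{-1/3}$.
\textup{(b)} For each initial shape, $\sup_n\EE\,W_{T_n}<\infty$.
\end{lem}

\noindent\textit{Proof of Lemma \ref{lem:diff}:}
(a) The process $\sin(\xi/2)^{1/3}$ takes values in $[0,1]$ and has drift $-\frac14\sin(\xi/2)^{1/3}$. Each jump increases it by at least $c\eps^{1/3}$.

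(b) By locality the roles of $w_1,w_2$ can be exchanged. So by Cauchy--Schwarz it suffices to bound $\EE\,e^{5T_n/24}$. The generator of $Z$ is $\mathcal L=3\partial_X^2+Q^{-1}(\sin X\,\partial_X-\sinh Y\,\partial_Y)$. With $Q_0=\cosh Y-1\le Q$ we find
\[
 \mathcal LQ^{1/7}=\tfrac17Q^{-13/7}\big(-\tfrac32Q^2-\tfrac1{14}\sin^2X+\tfrac12\sinh^2Y\big),\qquad
 \mathcal LQ_0^{1/7}\le-\tfrac17Q^{-13/7}\sinh^2Y.
\]
Also $\sin^2X+\sinh^2Y\ge Q(2-Q)$. Let $v=c+Q^{1/7}+Q_0^{1/7}$. Treating $Q\ge1$ and $Q\le1$ separately gives
$(\mathcal L+\frac5{24})v\le\frac5{24}(c+Q_0^{1/7})-\frac1{168}$.
For small $c$ this is negative once $Y$ is below a fixed level, which happens in bounded time. From then on $e^{5t/24}v$ is a supermartingale, and $v$ lies between two positive constants. \qed

We turn to theta functions. Put $D:=-4\partial_L$ and
\[
 E(y):=-\imag\theta_1(\imag y)=\sum_{n\in\ZZ}(-1)^nq^{(n+1/2)^2}e^{(2n+1)y},\qquad
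 \Theta(v):=\theta_4(\imag v)=e^{-v-L/4}E(v+L/2).
\]
Then $DE=E''$, $D\Theta=\Theta''$, $E'(0)=\theta_2\theta_3\theta_4$, and
\begin{equation}\label{eq:per}
 E(y+\pi\imag)=-E(y),\qquad E(y+nL)=(-1)^ne^{2ny+n^2L}E(y).
\end{equation}
Let $\ell=E'/E$, $h=E''/E$ and $h_0=h(0)=D\log E'(0)$. The addition formula for the Weierstrass $\zeta$-function takes the form
\begin{equation}\label{eq:add}
 h(x)+h(y)+h(z)+2\big(\ell(x)\ell(y)+\ell(y)\ell(z)+\ell(z)\ell(x)\big)=h_0\qquad(x+y+z=0).
\end{equation}
Let $\Psi$ be the piecewise linear function with nodes $L\ZZ$ that equals $x^2/L$ at the nodes. It is even and convex, $\Psi(x)\ge x^2/L$, and $\Psi(x)=|x|$ on $[-L,L]$. Put $\langle y\rangle=\min\{1,\mathrm{dist}(y,L\ZZ+\pi\imag\ZZ)\}$. The product formula for $\theta_1$ and \eqref{eq:per} give, uniformly for $L\ge L_0>0$,
\begin{equation}\label{eq:env}
 |E(y)|\asymp q^{1/4}e^{\Psi(\Re y)}\langle y\rangle.
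\end{equation}

Let $p_j(x)=\Im w_j/|x-w_j|^2$ and $\phi=\theta_2^{-2}\sqrt{p_1p_2}$, so that $A=\int_J\phi$. This is a M\"obius invariant, hence a function of the shape. For $w_1=\imag k$, $w_2=\imag$, Landen's transformation gives
\[
 \phi(x)=\frac{\pi}{4\mathbf K(k)\sqrt{(x^2+k^2)(x^2+1)}},\qquad \frac{\theta_2^2}{\theta_3^2}=\frac{2\sqrt k}{1+k}.
\]
Thus, for any $w_1,w_2$, the elliptic differential $\phi(z)\,dz$ has periods $L=\int_\RR\phi$ and $\pi\imag$, and
\begin{equation}\label{eq:geom}
 \frac{4\Im w_1\Im w_2}{\theta_2^4}=\frac{|w_1-\bar w_2|^2}{\theta_3^4}=\frac{|w_1-w_2|^2}{\theta_4^4},\qquad
 s_j=(x_2-x_1)\sqrt{p_j(x_1)p_j(x_2)}.
\end{equation}
In particular $A$ runs from $0$ to $L$ as $\xi$ runs from $0$ to $2\pi$.

\begin{lem}\label{lem:tau}
The product $\tau:=\tan(\pi\omega_1/2)\tan(\pi\omega_2/2)$ depends only on $A$ and $L$, namely $\tau=k\,\mathrm{sc}^2(2\mathbf K(k)A/\pi,\sqrt{1-k^2})$. As $L\to\infty$, uniformly in $A\in(0,L)$,
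\[
 \tau\sim q\,e^{2A}\left(\frac{1-e^{-2A}}{1-e^{-2(L-A)}}\right)^2.
\]
\end{lem}

\noindent\textit{Proof of Lemma \ref{lem:tau}:}
We have $\partial_{x_2}\log\tau=\sum_jp_j(x_2)/s_j$, and similarly for $x_1$. By \eqref{eq:geom},
\[
 \frac{\partial_{x_2}\log\tau}{\phi(x_2)}=-\frac{\partial_{x_1}\log\tau}{\phi(x_1)}
 =\frac{\theta_2^2}{x_2-x_1}\Big(\big(p_1(x_1)p_2(x_2)\big)^{-1/2}+\big(p_2(x_1)p_1(x_2)\big)^{-1/2}\Big).
\]
So $\tau$ does not change when $J$ slides along the boundary with $A$ fixed. For $w_1=\imag k$, $w_2=\imag$ and $J=[-x,x]$ we have $\tau=x^2/k$, which gives the formula. If $A\le L/2$, then $x\le\sqrt k$ and $A=(1+O(k))\,\mathrm{arsinh}(x/k)$. Hence $\tau\sim k\sinh^2A\sim4q\sinh^2A$. For $A\ge L/2$ pass to the complementary arc, which replaces $(A,\tau)$ by $(L-A,1/\tau)$. \qed

\section{Proofs of the main results.}

\subsection{Ratios of one-arm like events.}\label{sec:ratio}
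A \emph{ring} is either a round annulus, or a part of a domain that corresponds to a half-annulus centred on $\RR$ under a conformal map onto $\HP$. Its \emph{modulus} is the ratio of the radii. A \emph{circuit} is a lattice path in the ring separating its inner end from its outer end; in the second case it runs from boundary to boundary. In lattice limits the ring is kept fixed, after rescaling or in the conformal coordinate.

The next lemma plays the role of the couplings in \cite{GPS13} and \cite[Proposition 10]{Con15}. The proof is Kesten's argument \cite{K86}.

\begin{lem}\label{lem:ratio}
Let $V_{ij}$, $i,j\in\{1,2\}$, be increasing events of positive probability. Suppose that, for any two disjoint circuits $\gamma$ inside $\gamma'$ in a ring of modulus $M$, on the event that both are open,
\[
 V_{ij}=I_i(\gamma)\cap\{\gamma\lra\gamma'\}\cap O_j(\gamma').
\]
Here the \emph{inner event} $I_i(\gamma)$ depends on the sites strictly inside $\gamma$, and the \emph{outer event} $O_j(\gamma')$ on those strictly outside $\gamma'$. Then, in the lattice limit,
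\[
 \limsup\left|\frac{\prob(V_{11})\prob(V_{22})}{\prob(V_{12})\prob(V_{21})}-1\right|\le\eps(M),
\]
where $\eps(M)$ depends only on $M$ and tends to $0$ as $M\to\infty$.
\end{lem}

\noindent\textit{Proof of Lemma \ref{lem:ratio}:}
Fix $n$. For large $M$ we can choose $n$ concentric subrings, separated by gaps of modulus $8$, each of which contains an open circuit with probability at least $1-n^{-2}$. Number them from the inside, and let $\Gamma_l$ be the outermost open circuit in the $l$-th one. By FKG, given $V_{ij}$, all $\Gamma_l$ exist with probability at least $1-1/n$. By independence,
\[
 \prob(V_{ij},\ \Gamma_l=\gamma_l\text{ for all }l)=a_i(\gamma_1)M_1(\gamma_1,\gamma_2)\cdots M_{n-1}(\gamma_{n-1},\gamma_n)\,b_j(\gamma_n),
\]
where $a_i(\gamma)=\prob(I_i(\gamma))$, $b_j(\gamma)=\prob(\Gamma_n=\gamma,\,O_j(\gamma))$ and $M_l(\gamma,\gamma')=\prob(\Gamma_l=\gamma,\,\gamma\lra\gamma')$. The last connection refers only to the sites strictly between the circuits.

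Let $\beta$ be the middle curve of the $l$-th gap. Then
$M_l(\gamma,\gamma')\asymp\prob(\Gamma_l=\gamma,\,\gamma\lra\beta)\,\prob(\beta\lra\gamma')$
with universal constants. The upper bound follows from independence. For the lower bound, condition on the $l$-th subring and use RSW and FKG to add, inside the gap, an open circuit on each side of $\beta$ and an open path joining them.

After discarding circuits with zero rows, the $M_l$ are therefore positive matrices with uniformly bounded cross-ratios. By Birkhoff's theorem \cite{B57}, each has an image of bounded diameter in Hilbert's projective metric and contracts this metric by a fixed factor. So the vectors $M_1\cdots M_{n-1}b_j$, $j=1,2$, are proportional up to a factor $1+O(e^{-cn})$. The ratio in the statement is thus $1+O(1/n)$. \qed

We need the one-point asymptotics uniformly over domains. The argument is that of \cite{LSW02} followed by that of \cite{Con15}.

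\begin{lem}\label{lem:one}
Suppose that $r(w,\Omega)\to\infty$, that $r(w,\Omega)/r(w,\Omega')\to a\in(0,\infty)$, and that the harmonic measure of $J\subset\partial\Omega$ from $w$ tends to $\omega\in[0,1]$. Then
\[
 \frac{\prob_\Omega(w\lra J)}{\prob_{\Omega'}(w\lra\partial\Omega')}\to a^{-5/48}\sin(\pi\omega/2)^{1/3}.
\]
\end{lem}

\noindent\textit{Proof of Lemma \ref{lem:one}:}
Write $r=r(w,\Omega)$. We first show that $\rho/r$ has a limit law depending only on $\xi=2\pi\omega\in(0,2\pi)$. Let $\Phi$ be Lipschitz on $[0,1]$ and zero on $[0,e^{-t_0}]$. Let $\delta(\xi,t)$ be the difference between the largest and the smallest limit point of $\EE\,\Phi(e^{-t}\rho/r)$, over all sequences converging to $\xi$. It is bounded and upper semicontinuous, and $\delta(\cdot,t_0)=0$.

Explore until the time $T$ at which $\xi$ leaves $(\eps,2\pi-\eps)$ or $t+T=t_0$. The revealed closed hexagons touch $\cl(J)\cup\partial\Omega$, so by the Beurling estimate their removal changes $\rho$ by $o(r)$. Hence (P2) gives $\delta(\xi,t)\le\EE\,\delta(\xi_T,t+T)$.

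Let $I$ be an arc of length at most $3\eps$. Unless $I\lra\gamma_{\sqrt\eps}$, which has probability $O(\eps^{1/6})$, removing $\cl(I)$ from a subdomain changes its conformal radius by $O(\sqrt\eps\,r)$. Thus $\delta(\eps,t)=O(\eps^{1/6})$. Now let $J=\partial\Omega\setminus I$. Enlarging $J$ does not change $\rho$ at all unless a closed path joins $I$ to $\gamma_{1/2}$, since otherwise an open path from $J$ to $J$ separates $I$ from $w$. By FKG and (P1),
\[
 |\delta(2\pi-\eps,t)-\delta(2\pi-2\eps,t)|\le C\eps^{1/3}\eps^{1/6}.
\]
Iterate along the $\eps$-restarted process, stopped when $\xi=\eps$. Lemma \ref{lem:diff}(a) gives $\delta(\xi,0)=O(\eps^{1/6})$, so $\delta(\xi,0)=0$. The limit law therefore exists, and it is the one in (P3).

Next take arcs $J\subset\partial\Omega$ and $J'\subset\partial\Omega'$ with limiting harmonic measures $\omega,\omega'\in(0,1)$. Apply Lemma \ref{lem:ratio} to the events $\{w\lra J\}$ and $\{\rho<sr\}$ and their counterparts in $\Omega'$, in the annulus around $w$ with radii $2sr$ and $cr$. The hypothesis holds: if $\rho<sr$, then $\cl(J)$ crosses the annulus, so it contains every open circuit $\gamma$ there, and $\rho$ is determined inside $\gamma$. Letting $s\to0$ through continuity points of the limit laws, we get from (P3)
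\[
 \frac{\prob_\Omega(w\lra J)}{\prob_{\Omega'}(w\lra J')}\to a^{-5/48}\left(\frac{\sin(\pi\omega/2)}{\sin(\pi\omega'/2)}\right)^{1/3}.
\]
The harmonic measures $0$ and $1$ are reached by monotonicity and the bound
$0\le\prob(w\lra\partial\Omega)-\prob(w\lra J)\le\prob(w\lra\partial\Omega\setminus J)$. \qed

\subsection{Reduction to one space variable.}\label{sec:red}

\begin{prop}\label{prop:red}
Let $f(A,L)$ be a smooth solution, on $0<A<L$, of
\begin{equation}\label{eq:pde}
 Df=\tfrac32\,\partial_A^2f+2\ell(A)\,\partial_Af,
\end{equation}
and let $m:=(s_1s_2)^{1/6}\,\theta_2^{-1/6}(\theta_3\theta_4)^{1/12}f(A,L)$. Then $W_t\,m(\xi_t,Z_t)$ is a local martingale for \eqref{eq:sde} as long as $\xi\in(0,2\pi)$ and $d<\infty$.
\end{prop}

\noindent\textit{Proof of Proposition \ref{prop:red}:}
By locality we may use chordal $SLE_6$ in $\HP$ from $x_1$ to $\infty$, with $J=[x_1,x_2]$ and Loewner maps $g_t$. Let $z_1,\dots,z_4$ be the points $w_1,\bar w_1,w_2,\bar w_2$, and put
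\[
 \mathcal Z:=(x_2-x_1)^{1/3}\prod_{i,j=1}^2|x_i-w_j|^{-1/6}\prod_{a<b}|z_a-z_b|^{1/48}.
\]
Evaluated along the flow, $M_t=|g_t'(w_1)g_t'(w_2)|^{5/48}\mathcal Z$ is a local martingale. It is the $SLE_6(\rho)$ martingale of \cite[Theorem 6]{SW05}, with weight $2$ at $x_2$ and weight $-1$ at each $w_j$. By \eqref{eq:geom},
\[
 \mathcal Z=(4\Im w_1\Im w_2)^{-5/48}(4s_1s_2)^{1/6}\,\theta_2^{-1/6}(\theta_3\theta_4)^{1/12}.
\]
So $W_tm$ is a constant multiple of $M_tf$. By It\^o's formula it suffices to show that $\mathcal Gf=0$, where
\[
 \mathcal G:=3\partial_{x_1}^2+6(\partial_{x_1}\log\mathcal Z)\,\partial_{x_1}+\mathcal D.
\]
Here $\mathcal D$ is the derivative that keeps $x_1$ fixed and moves every other point $z$ with velocity $2/(z-x_1)$.

The integral $U(z)=\int_{w_1}^z\phi$ identifies the double cover branched at $z_1,\dots,z_4$ with $\CC/(L\ZZ+\pi\imag\ZZ)$. Write $U_j=U(x_j)$ and $\phi_j=\phi(x_j)$, so that $A=U_2-U_1$.

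Regard $\mathcal D(U(z))$ as a function of $U$. It is odd and $\pi\imag$-periodic, and it increases by $\mathcal DL$ under $U\mapsto U+L$. It is regular at the branch points, because $\mathcal D\log(z-z_a)$ is bounded there. Its only singularities come from the term $2\phi(z)/(z-x_1)$; they are simple poles at $\pm U_1$ modulo periods, with residue $2\phi_1^2$. These properties determine it. Since $\ell(y+L)=\ell(y)+2$, we obtain
\begin{equation}\label{eq:DU}
 \mathcal DU=2\phi_1^2\big(\ell(U-U_1)+\ell(U+U_1)\big),\qquad \mathcal DL=8\phi_1^2.
\end{equation}
Subtracting $2\phi(z)/(z-x_1)$ and letting $z\to x_1$ gives
\[
 \mathcal DU_1=2\phi_1^2\,\ell(2U_1)-3\phi'(x_1).
\]
The variable $z$ is a M\"obius function of $\wp(U)$. So the expressions of $\wp(U_1)-\wp(U_2)$ and of $\wp'$ through the $\sigma$-function yield
\[
 (x_2-x_1)^2\phi_1\phi_2=\frac{E(A)^2E(U_1+U_2)^2}{E'(0)^2E(2U_1)E(2U_2)}.
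\]
The left side has the same dependence on $x_1$ as $\mathcal Z^6$. Hence
\[
 6\,\partial_{x_1}\log\mathcal Z=2\phi_1\big(\ell(U_1+U_2)-\ell(A)-\ell(2U_1)\big).
\]
Combining these formulas,
\[
 \mathcal GU_1=2\phi_1^2\big(\ell(U_1+U_2)-\ell(A)\big),\qquad \mathcal GU_2=2\phi_1^2\big(\ell(U_1+U_2)+\ell(A)\big).
\]
The term $\ell(U_1+U_2)$ cancels in $\mathcal GA$. Therefore
$\mathcal Gf=\phi_1^2\big(3\partial_A^2f+4\ell(A)\partial_Af+8\partial_Lf\big)$, which vanishes by \eqref{eq:pde}. \qed

\subsection{Two explicit solutions.}\label{sec:sol}
Let
\[
 \chi(y):=\frac1\pi\int_0^\pi\frac{\theta_4(\sigma+\imag y)}{\theta_4(\sigma)^{5/2}}\,d\sigma,\qquad
 P:=E\Big(\frac{A+y}2\Big)E\Big(\frac{A-y}2\Big),\qquad g:=-\frac{P^{2/3}\chi(y)}{E(y)^2}.
\]
The function $\chi$ is entire and even, and it is real on $\RR$. For real $A$, the function $g$ is holomorphic in the strip $0<\Im y<\pi$, where we take the branch of $P^{2/3}$ that is positive on the imaginary axis. With paths running in this strip, define
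\begin{equation}\label{eq:F}
 F_\ra(A,L):=\sum_{n\in\ZZ}e^{\pi\imag n/3}\int_{2nL-A}^{2nL+A}g\,dy,\qquad
 F_\rc(A,L):=\int_{\RR+\pi\imag/2}g\,dy.
\end{equation}
The letters stand for ``arc'' and ``connected''. For $*\in\{\ra,\rc\}$ put
\begin{equation}\label{eq:m}
 m_*:=(s_1s_2)^{1/6}\,\nu\,E(A)^{-1/3}F_*(A,L),\qquad \nu:=\tfrac12\,\theta_2^{5/3}(\theta_3\theta_4)^{23/12}.
\end{equation}
Since $\Pi^6=s_1s_2\tau/4$, Lemma \ref{lem:tau} shows that $m_\ra/\Pi$ is a function of $A$ and $L$ alone. It is the function in Theorem \ref{thm:arc}:
\begin{equation}\label{eq:psi}
 \psi(A,L):=(4/\tau)^{1/6}\,\nu\,E(A)^{-1/3}F_\ra(A,L).
\end{equation}

\begin{prop}\label{prop:sol}
The functions $m_\ra$ and $m_\rc$ are real and have the following properties.
\begin{enumerate}
\item[\textup{(a)}] Both are of the form considered in Proposition \ref{prop:red}.
\item[\textup{(b)}] $m_\rc$ is smooth for $\xi\in[0,2\pi]$, and $m_\ra$ is smooth for $\xi\in(0,2\pi]$.
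\item[\textup{(c)}] Let $b=4\sqrt\pi\,\Gamma(2/3)/\Gamma(1/6)$. As $A\to0$, locally uniformly in $L$,
\[
 A^{-1/3}F_\ra\to2^{-1/3}\,b\,E'(0)^{-2/3}S,\qquad F_\rc\to N.
\]
\item[\textup{(d)}] As $d\to\infty$, $m_*-\Pi\to0$ uniformly in $\xi$ and $X$.
\end{enumerate}
\end{prop}

\noindent\textit{Proof of Proposition \ref{prop:sol}:}
We begin with a bound, uniform in $L\ge L_0$ and $0\le A\le L$. Write $x=\Re y$. The function $\chi(y)$ is the mean of $\Theta(v)^{-5/2}\Theta(v+y)$ over a vertical period, which we may move to $\Re v=(L_0-L)/2$. There $|\Theta(v)|\asymp1$. So \eqref{eq:env} gives $|\chi(y)|\le Ce^{\Psi(x)-|x|+C|x|/L}$, first for $x\ge0$ and then for all $x$ by evenness. By convexity, $\Psi(\frac{A+x}2)+\Psi(\frac{A-x}2)\le A+\Psi(x)$. As $C|x|/L-\Psi(x)/3$ is bounded above, we conclude that
\begin{equation}\label{eq:gbound}
 |g|\le C\,q^{-1/6}e^{2A/3-|x|}\ \big\langle\tfrac{A+y}2\big\rangle^{2/3}\big\langle\tfrac{A-y}2\big\rangle^{2/3}\langle y\rangle^{-2}.
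\end{equation}
So the expressions \eqref{eq:F} converge. Away from the singularities, and locally in $(A,L)$, derivatives of $g$ obey the same bound up to powers of $|x|$. This justifies the differentiations below.

\medskip\noindent\textbf{(a)}
Let $[\,\cdot\,]$ denote the mean over a vertical period against $\Theta(v)^{-5/2}\Theta(v+y)$. Let $\lambda_0,\mu_0$ be the values of $\Theta'/\Theta$ and $\Theta''/\Theta$ at $v$, and $\lambda_1,\mu_1$ their values at $v+y$. Integration by parts gives
\[
 \chi'=[\lambda_1]=\tfrac52[\lambda_0],\qquad\chi''=[\mu_1]=\tfrac52[\lambda_0\lambda_1].
\]
Formula \eqref{eq:add} for the triple $(v+y+L/2,\,-v-L/2,\,-y)$ reads
\[
 \mu_0+\mu_1+h(y)-2\lambda_0\lambda_1-2\ell(y)(\lambda_1-\lambda_0)=h_0.
\]
Hence $[\mu_0]=(h_0-h)\chi-\frac15\chi''+\frac65\ell\chi'$. Since $D\chi=[\mu_1-\frac52\mu_0]$,
\begin{equation}\label{eq:chi}
 D\chi=\tfrac32\chi''-3\ell\chi'+\tfrac52(h-h_0)\chi.
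\end{equation}
For $\Xi=\chi/E^2$ this becomes
\begin{equation}\label{eq:Xi}
 D\Xi=\big(\tfrac32\Xi'+3\ell\,\Xi\big)'+\big(\tfrac12h-\tfrac52h_0\big)\Xi.
\end{equation}

Next let $H=E(A)^{-1/3}P^{2/3}$, and let a subscript $\pm$ denote evaluation at $(A\pm y)/2$. Then
\[
 \frac{\partial_AH}H=\frac{\ell_++\ell_--\ell(A)}3,\qquad\frac{\partial_yH}H=\frac{\ell_+-\ell_-}3,\qquad\frac{DH}H=\frac{2h_++2h_--h(A)}3.
\]
Using $h=\ell'+\ell^2$ we get
\begin{align*}
 &H^{-1}\Big(D-\tfrac32\partial_A^2-2\ell(A)\partial_A+\tfrac32\partial_y^2-3\ell(y)\partial_y+\tfrac12h(y)\Big)H\\
 &\quad=\tfrac23(h_++h_--\ell_+\ell_-)+\tfrac16h(A)+\tfrac12h(y)-\tfrac13\ell(A)(\ell_++\ell_-)-\ell(y)(\ell_+-\ell_-)=\tfrac23h_0.
\end{align*}
The last equality is $\frac16$ times \eqref{eq:add} for $(\frac{A+y}2,\frac{A-y}2,-A)$ plus $\frac12$ times \eqref{eq:add} for $(\frac{A+y}2,\frac{y-A}2,-y)$. Together with \eqref{eq:Xi},
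\begin{equation}\label{eq:exact}
 \Big(D-\tfrac32\partial_A^2-2\ell(A)\partial_A+\tfrac{11}6h_0\Big)(H\Xi)=\partial_y\Big(\tfrac32H\Xi'-\tfrac32\Xi\,\partial_yH+3\ell(y)H\Xi\Big).
\end{equation}
It follows that $E'(0)^{11/6}E(A)^{-1/3}F_\rc$ solves \eqref{eq:pde}.

For $F_\ra$ we first note that the poles of $g$ at $y=jL$, $j\in\ZZ$, have no residues. Indeed, by \eqref{eq:per}, the logarithmic derivatives of $P^{2/3}$ and $(y-jL)^2/E(y)^2$ at $jL$ are $2j/3$ and $-4j$. The singular part of \eqref{eq:chi} gives $\chi'(jL)=\frac{10}3j\,\chi(jL)$. The three coefficients add up to zero.

The two endpoints $2nL\pm A$ carry the same exponent $2/3$. So each term of $F_\ra$ is a constant multiple of the integral over a figure-eight contour around them, along which $g$ returns to its initial branch. The right side of \eqref{eq:exact} integrates to zero over this contour. Hence $E'(0)^{11/6}E(A)^{-1/3}F_\ra$ solves \eqref{eq:pde} too. As $2\nu=\theta_2^{-1/6}(\theta_3\theta_4)^{1/12}E'(0)^{11/6}$, this proves (a).

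\medskip\noindent\textbf{(b)}
The factor $s_1s_2/E(A)^2$ is smooth and positive for $\xi\in[0,2\pi]$, since $s_1$, $s_2$ and $E(A)$ have simple zeros at both ends. The function $F_\rc$ is smooth for all real $A$, and it is real by the symmetry $y\mapsto-\bar y$.

The points $2nL\pm A$ cut $\RR$ into consecutive intervals $J_j$, with $J_0=(-A,A)$. On $J_j$ the function $e^{2\pi\imag j/3}g$ is real, and it has no residue. Thus $F_\ra=\sum_n(-1)^n\int_{J_{2n}}e^{4\pi\imag n/3}g\,dy$ is real, and for $A>L/2$
\[
 F_\ra=\Re\sum_{n\in\ZZ}\frac2{\sqrt3}\,e^{\pi\imag(2n+1)/6}\int_{(2n+1/2)L}^{(2n+5/2)L}g\,dy.
\]
To see this, note that the real part of $\frac2{\sqrt3}e^{\pi\imag(2n+1)/6}e^{-2\pi\imag j/3}$ equals $(-1)^n$, $0$ and $(-1)^{n+1}$ for $j=2n$, $2n+1$ and $2n+2$. The new paths stay away from all singularities as $A\to L$. So $F_\ra$ is smooth up to $A=L$.

\medskip\noindent\textbf{(c)}
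The substitution $y=\imag z$ gives $F_\rc(0,L)=N$. In the $n$-th term of $F_\ra$ put $y=2nL+Av$, with $v$ on the upper unit half-circle. By \eqref{eq:gbound} this term is at most $Cq^{-1/6}e^{-2|n|L}A^{1/3}$ for small $A$. After division by $A^{1/3}$ it converges, by \eqref{eq:per}, to
\[
 -(-1)^n\,4^{-2/3}E'(0)^{-2/3}e^{-20n^2L/3}\chi(2nL)\int_{-1}^1\frac{(1-v^2)^{2/3}}{v^2}\,dv.
\]
The integral equals $\Gamma(-\frac12)\Gamma(\frac53)/\Gamma(\frac76)=-2b$. Moreover
$\chi(2nL)=e^{4n^2L}\frac1\pi\int_0^\pi\theta_4(\sigma)^{-3/2}e^{-4\imag n\sigma}d\sigma$.
Summing over $n$ gives (c).

\medskip\noindent\textbf{(d)}
For $A$ bounded away from $0$, take each path in $F_\ra$ to consist of three sides of a rectangle of height $\pi/2$. On the vertical sides, the product of the three brackets in \eqref{eq:gbound} is at most $C(\Im y)^{-2/3}$. Together with the bound in (c) this shows that $|F_*|\le Cq^{-1/6}e^{2A/3}$ for all $A$.

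If $A\to\infty$, then $q^{1/6}e^{-2A/3}g\to-(2\sinh y)^{-2}$ on $\RR+\pi\imag/2$. By \eqref{eq:gbound} the vertical sides and the terms with $n\neq0$ are negligible, since $|x|\ge A$ on them. Dominated convergence gives $q^{1/6}e^{-2A/3}F_*\to\frac12$.

As $L\to\infty$ we have $\nu\sim2^{2/3}q^{5/12}$ and $E(A)\sim q^{1/4}e^A(1-e^{-2A})(1-e^{-2(L-A)})$. So Lemma \ref{lem:tau} yields, uniformly in $A$,
\[
 m_*=(1+o(1))\,\Pi\,(1-e^{-2A})^{-2/3}\cdot2q^{1/6}e^{-2A/3}F_*.
\]
If $A\to\infty$, this is $\Pi+o(1)$. If $A$ stays bounded, then $\Pi\le\tau^{1/3}\le Cq^{1/3}A^{2/3}$, so both $m_*$ and $\Pi$ tend to $0$. \qed

\subsection{Proof of Theorem \ref{thm:arc}.}\label{sec:pfarc}
For a marked lattice domain define
\[
 G_\ra:=\{w_1\lra J,\ w_2\lra J\},\qquad G_\rc:=G_\ra\cup\{w_1\lra w_2\},\qquad
 \mu_*:=\frac{\prob_\Omega(G_*)}{\prob_\Omega(w_1\lra\partial\Omega)\,\prob_\Omega(w_2\lra\partial\Omega)}.
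\]
Since $\psi=m_\ra/\Pi$, Theorem \ref{thm:arc} follows from Lemma \ref{lem:one} and the next proposition.

\begin{prop}\label{prop:conv}
Along every convergent sequence of marked lattice domains, $\mu_*$ tends to the value of $m_*$ at the limiting shape, for $*\in\{\ra,\rc\}$.
\end{prop}

\noindent\textit{Proof of Proposition \ref{prop:conv}:}
Let $\delta(\xi,Z)$ be the supremum of $\limsup|\mu_*-m_*(\xi,Z)|$ over all sequences converging to $(\xi,Z)$. This function is upper semicontinuous. We show in four steps that it vanishes.

\medskip\noindent\textit{Step 1: distant points.}
By FKG and Lemma \ref{lem:one}, $\liminf\mu_*\ge\Pi$. For an upper bound, let $\beta$ be the hyperbolic perpendicular bisector of $w_1$ and $w_2$. Remove the hexagons meeting $\beta$, and let $\Omega_j$ be the component of $w_j$. On $G_*$, each $w_j$ is joined within $\Omega_j$ either to $J$ or to the arc of $\partial\Omega_j$ along $\beta$. The events for $j=1,2$ are independent, and that arc has harmonic measure $O(e^{-d/2})$. So for $d\ge d_0>0$, Lemma \ref{lem:one} gives
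\[
 \limsup\mu_*\le\prod_{j=1}^2\Big(\sin(\pi\omega_j/2)^{1/3}+C(d_0)\,e^{-d/6}\Big).
\]
Thus $\delta$ is bounded on compact sets of shapes. By Proposition \ref{prop:sol}(d), $\delta\to0$ uniformly as $d\to\infty$.

\medskip\noindent\textit{Step 2: short arcs.}
Let $d$ range over a compact subset of $(0,\infty)$. Consider two arcs $J\subset J'$, and suppose that one of the following arcs $I$ has length at most $3\eps$:
\[
 \text{(i) } I=\partial\Omega\setminus J;\qquad\qquad\text{(ii) } I=J',\text{ in the case }*=\rc.
\]
Fix a small $\lambda$ and small disjoint hyperbolic discs around $w_1,w_2$ that avoid the region cut off by $\gamma_\lambda$.

Suppose that $G_*$ occurs for $J'$ but not for $J$. Then each $w_j$ is joined to the boundary of its disc, and $I\lra\gamma_\lambda$. Moreover no open path in the region separates $I$ from $\gamma_\lambda$. In case (i) such a path would connect to $J$ every $w_j$ that is joined to $I$, and in case (ii) it would connect $w_1$ to $w_2$. So a closed path joins $I$ to $\gamma_\lambda$ as well. By independence, FKG, (P1) and Lemma \ref{lem:one}, the values of $\mu_*$ for $J$ and $J'$ differ by at most $C\eps^{2/3}$ in the limit. With Proposition \ref{prop:sol}(b) this gives, for $0\le\eps'\le2\eps$,
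\begin{align}
 |\delta(2\pi-\eps',Z)-\delta(2\pi-2\eps,Z)|&\le C\eps^{2/3}&&(*=\ra,\rc),\label{eq:j1}\\
 |\delta(\eps',Z)-\delta(2\eps,Z)|&\le C\eps^{2/3}&&(*=\rc).\label{eq:j2}
\end{align}
The same argument without the closed path, together with Proposition \ref{prop:sol}(c), gives
\begin{equation}\label{eq:j3}
 \delta(\eps',Z)\le C\eps^{1/3}\qquad(*=\ra).
\end{equation}

\medskip\noindent\textit{Step 3: exploration.}
Let $\xi\in(\eps,2\pi-\eps)$ and $d<n$. Explore until the time $T$ at which $\xi$ leaves this interval or $d$ reaches $n$. All revealed open hexagons are joined to $J$. So the conditional probability of $G_*$ is its probability in the new marked domain $\Omega_T$, and
\[
 \mu_*(\Omega)=\EE\Bigg[\mu_*(\Omega_T)\prod_{j=1}^2\frac{\prob_{\Omega_T}(w_j\lra\partial\Omega_T)}{\prob_\Omega(w_j\lra\partial\Omega)}\Bigg].
\]
Up to time $T$ the shapes stay in a compact set and the $r_j$ are bounded below. By Step 1 and Lemma \ref{lem:one}, the integrand is bounded and the product is $(r_1r_2)^{-5/48}+o(1)$. On the other hand, Propositions \ref{prop:red} and \ref{prop:sol}(a) give $m_*(\xi,Z)=\EE[W_T\,m_*(\xi_T,Z_T)]$ for the limiting process. Subtract, and use (P2), Skorokhod's representation and Fatou's lemma. We obtain
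\begin{equation}\label{eq:sub}
 \delta(\xi,Z)\le\EE\big[W_T\,\delta(\xi_T,Z_T)\big].
\end{equation}

\medskip\noindent\textit{Step 4: iteration.}
Apply \eqref{eq:sub} repeatedly along the $\eps$-restarted process up to time $T_n$. If $*=\ra$, stop also when $\xi$ hits $\eps$, and use \eqref{eq:j3}. By \eqref{eq:j1} and \eqref{eq:j2}, each jump costs at most $C_n\eps^{2/3}$. By Lemma \ref{lem:diff}(a), the expected number of jumps is at most $C_n\eps^{-1/3}$. Hence
\[
 \delta(\xi,Z)\le C_n\eps^{1/3}+\EE[W_{T_n}]\,\sup_{d=n}\delta.
\]
Let $\eps\to0$ and then $n\to\infty$. Lemma \ref{lem:diff}(b) and Step 1 show that $\delta=0$ for $\xi\in(0,2\pi)$. By \eqref{eq:j1}--\eqref{eq:j3} it also vanishes at $\xi=0$ and $\xi=2\pi$. \qed

\subsection{Proof of Theorem \ref{thm:main}.}\label{sec:pfmain}
We start with the statement on lattice domains, which includes the case $w_1,w_2\in\HP$. Let $J$ be an arc starting with a boundary edge of $u$, whose length tends to a small $\xi>0$. After passing to a subsequence, the marked domains converge.

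Apply Lemma \ref{lem:ratio} in a ring separating $J$ from $w_1$ and $w_2$, whose modulus tends to infinity as $\xi\to0$. The inner events are $\{u\lra\gamma\}$ and $\{J\lra\gamma\}$. The outer events are $\{w_1\lra\gamma',\,w_2\lra\gamma'\}$ and $\{w_j\lra\gamma'\}$. We get, for $j=1,2$,
\[
 \frac{\prob(u\lra w_1\lra w_2)}{\prob(u\lra w_j)}=(1+o(1))\,\frac{\prob(G_\ra)}{\prob(w_j\lra J)},
\]
where the lattice limit is taken first and then $\xi\to0$. For a trivial arc, $G_\rc=\{w_1\lra w_2\}$. So Lemma \ref{lem:one} and Proposition \ref{prop:conv} show that the ratio in the theorem converges to
\[
 \lim_{\xi\to0}\frac{m_\ra^2}{\Pi}\cdot\frac1{m_\rc|_{\xi=0}}.
\]
Here $m_\rc|_{\xi=0}>0$, because $\mu_\rc$ is bounded below by RSW and FKG. As $\xi\to0$ we have $s_1s_2\sim\theta_2^4A^2$ by \eqref{eq:geom}, and $\Pi\sim(s_1s_2/4)^{1/3}$. By Proposition \ref{prop:sol}(c),
\[
 \frac{m_\ra^2}\Pi\to\frac{\nu^2b^2S^2}{E'(0)^2},\qquad m_\rc|_{\xi=0}=\nu\,\theta_2^{2/3}E'(0)^{-1/3}N.
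\]
The quotient is $\frac12b^2\,\theta_2^{-2/3}(\theta_3\theta_4)^{1/4}S^2/N=K(d)$, whatever the position of $u$.

Next let $d\to\infty$. Then $S,\theta_3,\theta_4\to1$. By \eqref{eq:gbound} and dominated convergence,
\[
 \theta_2^{2/3}N\to2^{-2/3}\int_\RR\frac{(1-\imag\sinh x)^{2/3}}{\cosh^2x}\,dx
 =2^{-2/3}\int_{-\pi/2}^{\pi/2}\cos^{1/3}\!\alpha\,\cos\frac{2\alpha}3\,d\alpha=\frac{\sqrt\pi\,\Gamma(4/3)}{\Gamma(5/6)},
\]
where $\sinh x=\tan\alpha$. With the reflection formula and $\Gamma(1/6)=2^{-1/3}\sqrt{3/\pi}\,\Gamma(1/3)^2$, this gives $K(d)\to K_F$.

Finally let $w_2\in\RR$. Apply Lemma \ref{lem:ratio} around $w_2$, with inner events $\{w_2\lra\gamma\}$ and $\{w_2+\imag\eps\lra\gamma\}$. The outer events are the connection of $\gamma'$ to both of $u,w_1$, and to one given point of the two. It follows that
\begin{equation}\label{eq:bdry}
 \lim_{\eps\to0}\ \limsup_{\eta\to0}\left|\frac{R_\eta(u,w_1,w_2+\imag\eps)}{R_\eta(u,w_1,w_2)}-1\right|=0.
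\end{equation}
This does not require $u$ to be real. For $w_1\in\HP$ it gives $R_\eta(u,w_1,w_2)\to K_F$. A second application, at $w_1$, covers the case of three real points. \qed

\subsection{Proof of Theorem \ref{thm:bulk}.}\label{sec:pfbulk}
\textbf{(a)} Let $\Lambda=\pi/L\to\infty$. By Poisson summation,
\[
 \theta_4(z)=\sqrt\Lambda\sum_{n\in\ZZ}e^{-(z-\pi/2-n\pi)^2/L},\qquad
 \theta_1(z)=\sqrt\Lambda\sum_{n\in\ZZ}(-1)^ne^{-(z-\pi/2-n\pi)^2/L}.
\]
In particular $\theta_2\sim\theta_3\sim\sqrt\Lambda$ and $\theta_4\sim2\sqrt\Lambda\,e^{-\pi\Lambda/4}$. In $S$ and $N$ we integrate over $|\sigma|\le\pi/2$ and put $\sigma=s/\Lambda$. We use
\[
 \int_\RR\frac{e^{as}}{\cosh^ps}\,ds=2^{p-1}\,\frac{\Gamma(\frac{p+a}2)\Gamma(\frac{p-a}2)}{\Gamma(p)}.
\]
The integrand of $S$, divided by its value at $0$, is at most $Ce^{-3|s|/4}$ and tends to $\cosh(3s/4)\cosh^{-3/2}s$. Therefore
\[
 S\sim\frac{\sqrt3}{4\pi}\cdot\frac{\Gamma(1/8)\Gamma(3/8)}{\sqrt{8\pi}}\,\Lambda^{-5/4}e^{9\pi\Lambda/32}.
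\]
In $N$ we move the contour to $z=\pi/4+\imag\sqrt L\,v$, $v\in\RR$, which passes through the saddle point for $\sigma=0$. On this line both $\theta_1$ factors are uniformly asymptotic to their terms with $n=0$. The value of the integrand at $s=v=0$ is asymptotic to $2^{-5/2}\Lambda^{-13/12}e^{\pi\Lambda/2}$. Divided by this value, the integrand is bounded in modulus by $Ce^{-2v^2/3-5|s|/4}$ and tends to $e^{-2v^2/3}e^{s/2}\cosh^{-5/2}s$. Therefore
\[
 N\sim6^{-1/2}\Lambda^{-31/12}e^{\pi\Lambda/2}.
\]
In \eqref{eq:K} the powers of $\Lambda$ and the exponentials cancel, and the constant that remains is $K_0$.

Now fix distinct $w,z\in\HP$, and let two distinct points $w_1,w_2$ tend to $w$. Apply Lemma \ref{lem:ratio} in an annulus around $w$, with inner events $\{w_1\lra\gamma,\,w_2\lra\gamma\}$ and $\{w_j\lra\gamma\}$, and outer events $\{\gamma'\lra z\}$ and $\{\gamma'\lra0\}$. It shows that $R_\eta(z,w_1,w_2)/R_\eta(0,w_1,w_2)$ is close to $1$. By Theorem \ref{thm:main},
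\begin{equation}\label{eq:ope}
 \lim_{w_1,w_2\to w}\ \limsup_{\eta\to0}|R_\eta(z,w_1,w_2)-K_0|=0.
\end{equation}
The same holds for the full-plane ratio. Indeed, the outer event $\{\gamma'\lra z\}$ may be taken in the full plane. Moreover, by FKG, given $w_1\lra w_2$ in the plane, the annulus contains an open circuit with probability close to $1$, and then the two points are also connected in $\HP$. The limit of the full-plane ratio is a constant by \cite{Cam24}, so it equals $K_0$.

\medskip\noindent\textbf{(b)} Suppose that such an $f$ exists, and let $R$ be the limit of $R_\eta$. Fix $z,z'\in\HP$ and put $a(w)=f(w,z)/f(w,z')$ for $w\ne z,z'$. By \eqref{eq:ope},
\[
 a(w_1)a(w_2)=\frac{R(z,w_1,w_2)}{R(z',w_1,w_2)}\to1\qquad\text{as }w_1,w_2\to w,\ w_1\neq w_2.
\]
Applying this to the pairs $(w,w_1)$, $(w,w_2)$ and $(w_1,w_2)$ gives $a(w)^2=1$. So $R$ does not depend on its first argument, and by symmetry it is constant. Let one point approach $\RR$. Then \eqref{eq:bdry} and Theorem \ref{thm:main} show that $K$ is constant. This contradicts $K_0\ne K_F$. \qed

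\begin{thebibliography}{99}\small
\bibitem{ACSW} M. Ang, G. Cai, X. Sun, B. Wu, Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.
\bibitem{AL20} F. Atai, E. Langmann, Exact solutions by integrals of the non-stationary elliptic Calogero--Sutherland equation, J. Integrable Syst. 5 (2020).
\bibitem{BI12} D. Beliaev, K. Izyurov, A proof of factorization formula for critical percolation, Comm. Math. Phys. 310 (2012) 611--623.
\bibitem{B57} G. Birkhoff, Extensions of Jentzsch's theorem, Trans. Amer. Math. Soc. 85 (1957) 219--227.
\bibitem{Cai26} G. Cai, Boundary four-point connectivities of conformal loop ensembles, arXiv:2603.28161.
\bibitem{Cam24} F. Camia, Conformal covariance of connection probabilities and fields in 2D critical percolation, Comm. Pure Appl. Math. 77 (2024) 2138--2176.
\bibitem{CN07} F. Camia, C. M. Newman, Critical percolation exploration path and $SLE_6$: a proof of convergence, Probab. Theory Related Fields 139 (2007) 473--519.
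\bibitem{Con15} R. P. Conijn, Factorization formulas for 2D critical percolation, revisited, arXiv:1502.04387.
\bibitem{DV11} G. Delfino, J. Viti, On three-point connectivity in two-dimensional percolation, J. Phys. A 44 (2011) 032001.
\bibitem{DF84} V. S. Dotsenko, V. A. Fateev, Conformal algebra and multipoint correlation functions in 2D statistical models, Nuclear Phys. B 240 (1984) 312--348.
\bibitem{DJNS26} M. Downing, J. L. Jacobsen, R. Nivesvivat, H. Saleur, Two-point functions in boundary loop models, arXiv:2602.12000.
\bibitem{FLNO09} V. A. Fateev, A. V. Litvinov, A. Neveu, E. Onofri, A differential equation for a four-point correlation function in Liouville field theory and elliptic conformal blocks, J. Phys. A 42 (2009) 304011.
\bibitem{GPS13} C. Garban, G. Pete, O. Schramm, Pivotal, cluster, and interface measures for critical planar percolation, J. Amer. Math. Soc. 26 (2013) 939--1024.
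\bibitem{G99} G. Grimmett, Percolation, 2nd ed., Springer, 1999.
\bibitem{JSW26} S. Jin, X. Sun, B. Wu, Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT, arXiv:2611.27767.
\bibitem{KS17} A. Kemppainen, S. Smirnov, Random curves, scaling limits and Loewner evolutions, Ann. Probab. 45 (2017) 698--779.
\bibitem{K86} H. Kesten, The incipient infinite cluster in two-dimensional percolation, Probab. Theory Related Fields 73 (1986) 369--394.
\bibitem{KhS21} M. Khristoforov, S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.
\bibitem{KSZ06} P. Kleban, J. J. H. Simmons, R. M. Ziff, Anchored critical percolation clusters and 2D electrostatics, Phys. Rev. Lett. 97 (2006) 115702.
\bibitem{LSW02} G. F. Lawler, O. Schramm, W. Werner, One-arm exponent for critical 2D percolation, Electron. J. Probab. 7 (2002), no. 2.
\bibitem{MW26} J. Miller, W. Werner, On the direct SLE-martingale approach to the integrability of Conformal Loop Ensembles, arXiv:2610.31648.
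\bibitem{RT05} S. Ribault, J. Teschner, $H_3^+$-WZNW correlators from Liouville theory, J. High Energy Phys. 06 (2005) 014.
\bibitem{SW05} O. Schramm, D. B. Wilson, SLE coordinate changes, New York J. Math. 11 (2005) 659--669.
\bibitem{SKZ07} J. J. H. Simmons, P. Kleban, R. M. Ziff, Exact factorization of correlation functions in two-dimensional critical percolation, Phys. Rev. E 76 (2007) 041106.
\bibitem{SZK09} J. J. H. Simmons, R. M. Ziff, P. Kleban, Factorization of percolation density correlation functions for clusters touching the sides of a rectangle, J. Stat. Mech. (2009) P02067.
\bibitem{S01} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, C. R. Acad. Sci. Paris S\'er. I 333 (2001) 239--244.
\bibitem{W09} W. Werner, Lectures on two-dimensional critical percolation, arXiv:0710.0856.
\bibitem{WW} E. T. Whittaker, G. N. Watson, A Course of Modern Analysis, 4th ed., Cambridge University Press, 1927, Chapters XX--XXII.
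\end{thebibliography}

\end{document}
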